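\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\Fc}{\mathfrak c}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\FX}{\mathfrak X}
\newcommand{\bk}{\mathbf k}
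\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\bG}{\boldsymbol\Gamma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[Newton polygons of local systems on a curve]{The nilpotent cone and the Newton polygons of local systems on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distribution of the generic Newton polygons of the irreducible local systems of any fixed rank on a projective curve over $\BF_{p^m}$, for fixed genus, fixed $m\ge2$, and $p$ tending to infinity. The result holds uniformly for all curves. The limit is the law of the mean of $m$ independent polygons, drawn from a finitely supported measure that is defined by the nilpotent cone of the Hitchin morphism. We deduce it from an equidistribution theorem for the fixed points of Frobenius on the de Rham moduli space. For every $m\ge1$, the proportion of nearly isoclinic local systems tends to an explicit positive number, given by a value of the Witten zeta function.
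\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a compact Riemann surface, Non-Abelian Hodge Theory places the variations of Hodge structure inside the nilpotent cone of the Hitchin morphism. In characteristic $p$ there is a Frobenius-twisted form of the theory \cite{OV}, \cite{Gr}, \cite{CZ}. By means of very good splittings, de Cataldo, Groechenig and Zhang \cite{dCGZ} proved that it respects semistability. In particular, it identifies the nilpotent cone with the moduli space of semistable connections with nilpotent $p$-curvature. Over a finite field, the counterpart of a variation of Hodge structure is an $F$-isocrystal, and the counterpart of its Hodge type is its generic Newton polygon. Our aim is to show that the nilpotent cone governs the statistics of these polygons.

Fix $n,g\ge2$ and put $r=n^2(g-1)+1$. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\BF_q$, with $q=p^m$. Let $S(X)$ be the set of isomorphism classes of irreducible rank $n$ $\overline\BQ_\ell$-local systems on $X_{\overline\BF_q}$ that are fixed by Frobenius. Equivalently \cite{LL}, these are the everywhere unramified absolutely cuspidal automorphic representations of $GL_n$, up to twist by characters of the degree. Fix a $p$-adic valuation $v$ on $\overline\BQ$ with $v(p)=1$. Each $\CL\in S(X)$ has a generic Newton polygon
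\[
\nu(\CL)=(\nu_1\ge\dots\ge\nu_n),\qquad \textstyle\sum\nu_a=0.
\]
It lists the valuations of the Frobenius eigenvalues at almost every closed point, divided by the degree of the point over $\BF_p$ and normalized to have sum zero.

The size of $S(X)$ is known by the work of Drinfeld \cite{Dr} and Yu \cite{Yu}: it is asymptotic to $q^r$. Deligne \cite{De} proposed to explain the count by viewing $S(X)$ as the set of fixed points of Frobenius on a $p$-adic domain of the de Rham moduli space, and Abe and Yu \cite{AY} have recently proved the corresponding Lefschetz formula. As for the polygons, Drinfeld and Kedlaya \cite{DK}, refining V.~Lafforgue \cite{VL}, proved that $\nu_a-\nu_{a+1}\le1$. Thus $\nu(\CL)$ lies in a parallelepiped, two opposite vertices of which are the isoclinic polygon $0$ and the polygon
\[
\rho=\big(\tfrac{n-1}2,\tfrac{n-3}2,\dots,\tfrac{1-n}2\big).
\]
These results do not say where the fixed points lie in the moduli space, nor where the polygons lie in the parallelepiped.

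In this paper, we answer both questions for $m\ge2$ and $p$ large. In Definition \ref{defmu} we attach to a curve a probability measure $\mu$ on the set of components of the limit of the graph of $\nabla\mapsto t\nabla$ as $t\to0$. Each component of positive mass carries a polygon, so that $\mu$ gives a probability measure $\lambda_X$ on finitely many rational polygons. For given $n$ and $g$ only finitely many measures $\lambda_X$ occur. We show in Theorem \ref{equi} that the fixed points of Frobenius equidistribute according to $\mu$. We deduce in Theorem \ref{main} that, for every continuous function $\varphi$ and uniformly in $X$,
\begin{equation}\label{law}
\frac1{|S(X)|}\sum_{\CL\in S(X)}\varphi(\nu(\CL))=\int\varphi\Big(\frac{\delta^1+\dots+\delta^m}m\Big)\,d\lambda_X(\delta^1)\cdots d\lambda_X(\delta^m)+o(1)
\end{equation}
as $p\to\infty$. There is no genericity or ordinarity assumption on $X$. One may compare (\ref{law}) with Stickelberger's theorem, which writes the valuation of a Gauss sum over $\BF_{p^m}$ as a sum of $m$ digits.

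The mass of $\lambda_X$ at $0$ does not depend on $X$. It is
\begin{equation}\label{w}
w_{g,n}=\zeta_{SU(n)}(2g-2)\prod_{i=2}^n\Big(\frac{i^{2i+1}}{(2\pi)^{2i-2}\,(i!)^2}\Big)^{g-1},
\end{equation}
where $\zeta_{SU(n)}(s)$ is the sum of $(\dim V)^{-s}$ over the irreducible representations $V$ of $SU(n)$. For instance, $w_{2,2}=1/3$ and $w_{2,3}=3/280$. We show in Corollary \ref{isoclinic} that for every $m\ge1$, prime fields included, and every $0<\epsilon<1/m$,
\begin{equation}\label{prop}
\frac{|\{\CL\in S(X):\nu_1-\nu_n<\epsilon\}|}{|S(X)|}\longrightarrow w_{g,n}^{\,m}.
\end{equation}
The polygon $\rho$ is approached by a positive proportion as well. So there is no single typical Newton polygon.

The proof has to deal with the fact that the fixed points are defined over very ramified fields, and that their reductions modulo $p$ need not be isolated in the scheme of fixed points. We count them by interpolation. Hecke eigenvalues extend to sections of a line bundle of degree $O(p)$ on a thickening of the nilpotent cone. By Rankin--Selberg theory and the product formula, these sections separate most fixed points with a bounded loss of $p$-adic precision (\S\ref{secequi}). This bounds the number of fixed points near a given subvariety by the length of a module of sections. We show in \S\ref{secasy} that this length is asymptotically an Euler characteristic, and we compute the latter in \S\ref{secchi}. The upper bounds add up to Yu's count, so each of them is an equality.

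The alternation of the Cartier transform with the scaling $\nabla\mapsto p\nabla$ is a form of the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ19}, which Esnault and Groechenig \cite{EG} applied to rigid connections. Computing Frobenius on tautological classes is in the spirit of \cite{dCMSZ}. The closest numerical results that we know of concern the degree of Frobenius pullback on rank two bundles \cite{Os}, \cite{LP08}, \cite{KW}, \cite{Zh}; see also \cite{PP} for the other components of the rank two nilpotent cone. For a general curve of genus two this degree is $(p^3+2p)/3$, in agreement with $w_{2,2}=1/3$.

For $m=1$ we obtain (\ref{law}) in rank two, and only a part of it in higher rank; see Theorem \ref{prime}. We do not treat the limit in which $p$ is fixed and $m$ grows.

\section{The measure attached to a curve}\label{secmu}

In this section, $C$ is a smooth projective connected curve of genus $g$ over an algebraically closed field of characteristic zero. All the moduli spaces are in rank $n$ and degree zero.

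\subsection{Reminder on the moduli spaces}\;

Let $M_{Hod}\to\BA^1$ be the moduli space of semistable $t$-connections \cite{Si94}. Its fibers $M_{dR}$ at $t=1$ and $M_{Dol}$ at $t=0$ are normal varieties of dimension $2r$. The superscript $sss$ denotes the reduced strictly semistable locus, whose complement is smooth over $\BA^1$. Every connection is semistable, and it is stable if and only if it is irreducible. Simpson's construction gives an ample line bundle $\Theta$, which is a determinant of cohomology. On the base of a family $\CU$, the class $c_1(\Theta)$ is a positive multiple of $-\int_C\mathrm{ch}_2(\CU)$. We take the same multiple for all curves.

The Hitchin morphism $h:M_{Dol}\to A\cong\BA^r$ is projective and flat. Let $\Lambda=h^{-1}(0)$ be the nilpotent cone, and let $[\Lambda]=\sum m_\alpha[\Lambda_\alpha]$ be its cycle. We put
\[
\vol(\Lambda_\alpha)=\frac{\Theta^r\cdot[\Lambda_\alpha]}{\Theta^r\cdot[\Lambda]},\qquad\text{so that}\quad\sum_\alpha m_\alpha\vol(\Lambda_\alpha)=1.
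\]
Since $\Lambda^{sss}$ consists of direct sums of nilpotent Higgs bundles of smaller rank, we have that
\begin{equation}\label{dimsss}
\dim\Lambda^{sss}=r-2(n-1)(g-1)+1<r.
\end{equation}

We also need a fine moduli space. Fix a point $o\in C$. Let $P_{Hod}$ parametrize semistable $t$-connections $E$ with a line $l\subset E|_o$ that lies in no proper subobject of degree zero. It carries a universal bundle $\CU$, which we normalize so that $l$ is trivial. By variation of GIT, the morphism $\pr:P_{Hod}\to M_{Hod}$ is projective and $\det\CU|_o$ is relatively ample. Over the stable locus, $\pr$ is a $\BP^{n-1}$-bundle.

\subsection{The graph of the scaling action}\;

Let $\Gamma=\Gamma(C)$ be the normalization of the closure of
\[
\{(x,t\cdot x):x\in M_{dR},\ t\ne0\}\subset M_{dR}\times M_{Hod}.
\]
Its fiber $\Gamma_0$ at $t=0$ has pure dimension $2r$. We write $[\Gamma_0]=\sum e_Y[Y]$.

Let $\Fo$ be the ring of integers of an algebraically closed field with a real valuation $v$ that is trivial on the ground field. Let $\gamma\in\Gamma(\Fo)$ be a point with $v(t)=1$ and with stable generic fiber. It is given by an irreducible connection with two lattices that have semistable reduction: a lattice $V$ preserved by $\nabla$, and a lattice $E$ preserved by $t\nabla$. We write $\iota:V[1/t]\to E[1/t]$ for the identification, and $\theta$ for the reduction of $t\nabla$ on $E$. Since $V$ exists, the operator $t\nabla$ is topologically nilpotent, and so $\theta$ is nilpotent. Therefore $\Gamma_0$ maps set-theoretically into $M_{dR}\times\Lambda$.

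Assume that both reductions are stable. Then $V$ and $E$ are unique up to scalars. At the generic point of the special fiber of the curve, there is a basis $(e_a)$ of $V$ and there are constants $c_a$ such that $(c_a^{-1}e_a)$ is a basis of $E$. We order the numbers $\delta_a=v(c_a)$ decreasingly, we scale $E$ so that their sum is zero, and we put $\delta(\gamma)=(\delta_1,\dots,\delta_n)$.

Recall that a bundle is very stable if it has no nonzero nilpotent Higgs field, and that a general stable bundle is very stable \cite{Lau}.

\begin{lem}\label{delta}
With the notation above:
\begin{enumerate}
\item $\delta_a-\delta_{a+1}\le1$ for all $a$;
\item if $\theta\ne0$, then $\delta_1-\delta_n\ge1$;
\item $\theta^{n-1}\ne0$ if and only if $\delta=\rho$;
\item if the reduction of $E$ is a very stable bundle, then $\delta=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\nabla e_b=\sum_aA_{ab}e_a$, with $v(A_{ab})\ge0$. The $(a,b)$ entry of $t\nabla$ on $E$ has valuation
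\[
1+\delta_a-\delta_b+v(A_{ab})\ge0.
\]
If $\delta_s-\delta_{s+1}>1$, then $e_1,\dots,e_s$ span a subconnection of the reduction of $V$, which is irreducible. This proves (1). The $(a,b)$ entry of $\theta$ vanishes unless $\delta_b-\delta_a\ge1$. This proves (2) and, together with (1), the direct implication in (3). Conversely, if $\delta=\rho$, then $v(A_{ab})>0$ for $a>b+1$. Irreducibility then forces $v(A_{b+1,b})=0$ for all $b$, so that $\theta^{n-1}\ne0$.

For (4), suppose that $\nabla$ does not preserve $E$. Then, for some constant $c$ with $v(c)>0$, the operator $c\nabla$ preserves $E$ and reduces to a nonzero Higgs field. This field is nilpotent, as above, which is a contradiction. So $\nabla$ preserves $E$. A multiple of $\iota$ now reduces to a nonzero horizontal map out of an irreducible connection, hence to an isomorphism.
\end{proof}

\begin{lem}\label{const}
Let $Y$ be a component of $\Gamma_0$ whose general point is stable in both factors. Then $\delta(\gamma)$ takes a constant value $\delta_Y\in\BQ^n$ on the points $\gamma$ that reduce into a dense open subset of $Y$.
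\end{lem}
\begin{proof}
\'Etale locally near the generic point of $Y$ there are universal families $V$, $E$ and $\iota$. Let $\varpi$ be an equation of $Y$ in the normal variety $\Gamma$. We can write $\wedge^s\iota=\varpi^{a_s}\iota_s$, where $\iota_s$ is regular and does not vanish identically on the curve over any point of a dense open subset of $Y$. Hence $v(\wedge^s\iota)=a_s/e_Y$ at $\gamma$. Before normalization, this is the sum of the $s$ smallest $\delta_a$.
\end{proof}

\subsection{Introducing the measures $\mu$ and $\lambda_C$}\;

Given an $r$-cycle $Z$ on $M_{dR}$, let $\deg Z$ be the degree over $A$ of the cycle $\lim_{t\to0}t\cdot Z$ on $M_{Dol}$. The degree of a coherent sheaf with support of dimension at most $r$ is the degree of its $r$-cycle.

\begin{defn}\label{defmu}
Let $Y$ be a component of $\Gamma_0$. If $Y$ dominates a component $\Lambda_\alpha$, let $Y_y$ be its general fiber, viewed as an $r$-cycle on $M_{dR}$, and put
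\[
\mu(Y)=e_Y\cdot\deg(Y_y)\cdot\vol(\Lambda_\alpha).
\]
Otherwise put $\mu(Y)=0$. For $Z\subset\Gamma_0$ closed, put $\mu(Z)=\sum_{Y\subset Z}\mu(Y)$. Finally, let $\lambda_C$ be the measure $\sum_{\mu(Y)>0}\mu(Y)\,[\delta_Y]$ on $\BR^n$.
\end{defn}

The following lemma and (\ref{dimsss}) show that $\delta_Y$ is defined when $\mu(Y)>0$.

\begin{lem}\label{wedge}
If $\mu(Y)>0$, then at a general point $(x,y)$ of $Y$ the connections $\wedge^sx$, for $1\le s<n$, are irreducible.
\end{lem}
\begin{proof}
The locus in $M_{Hod}$ where some exterior power is not stable is closed and $\BG_m$-invariant. If it contained a general fiber $Y_y$, it would contain the limit cycle, and so it would meet a general Hitchin fiber. But a general spectral curve has monodromy group $\mathfrak S_n$, and the sums of $s$ of its sheets are distinct. Hence the characteristic polynomial of $\wedge^s\theta$ is irreducible, and the exterior powers are stable.
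\end{proof}

\begin{prop}\label{lambda}
The measure $\lambda_C$ is a probability measure. Its mass at $0$ is $w_{g,n}$, and its other atoms satisfy $\delta_1-\delta_n\ge1$. Its mass at $\rho$ is the sum of $m_\alpha\vol(\Lambda_\alpha)$ over the components on which $\theta^{n-1}$ is generically nonzero, and this sum is positive.
\end{prop}
\begin{proof}
We prove in Lemma \ref{mass} below, by reduction modulo $p$, that the components $Y$ over $\Lambda_\alpha$ have total mass $m_\alpha\vol(\Lambda_\alpha)$. The nilpotent point of a Hitchin section has $\theta^{n-1}\ne0$. In view of Lemma \ref{delta}, it remains to compute the mass of the component $N=\{\theta=0\}$.

On the cotangent space at a very stable bundle, $h$ is a finite map given by homogeneous polynomials. For $i\ge2$, there are $(2i-1)(g-1)$ of degree $i$. Hence $m_N=\prod_i i^{(2i-1)(g-1)}$; see \cite{BNR}, \cite{HH}. Normalize $\Theta$ to be the generalized theta divisor. It is a principal polarization on the smooth Hitchin fibers, so that $\Theta^r\cdot[\Lambda]=r!$. Witten's volume formula \cite{Wi}, which is the leading term of the Verlinde formula, reads
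\[
\frac{\Theta^r\cdot[N]}{r!}=\zeta_{SU(n)}(2g-2)\,\Big((2\pi)^{n(n-1)/2}\prod_{i<n}i!\Big)^{2-2g}.
\]
The product of this number with $m_N$ is (\ref{w}).
\end{proof}

\begin{rmk}\label{strata}
All the constructions above spread out from the generic point of an integral base of characteristic zero. By noetherian induction, the moduli stack of curves over $\BQ$ has a finite stratification such that $\lambda_C$ is constant on each stratum. We extend the stratification over a localization of $\BZ$. For a curve $X$ of large characteristic, $\lambda_X$ denotes the measure attached to its stratum. It is unchanged by Frobenius twists.
\end{rmk}

\section{$F$-isocrystals and the Cartier transform}

\subsection{Reminder on local systems and their companions}\label{secls}\;

Let $X/\BF_q$ be as in the Introduction, with $p$ large enough that there is a point $o\in X(\BF_q)$. We extend each $\CL\in S(X)$ to $X$ in such a way that Frobenius has determinant $1$ at $o$. Then $\det\CL$ has finite order. We use the following results.
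\begin{enumerate}
\item We have $|S(X)|=q^r+O(q^{r-1/2})$, uniformly in $X$ \cite[Th\'eor\`eme 1.1]{Yu}.
\item The Frobenius eigenvalues of $\CL$ are algebraic, of weight zero, and units away from $p$. The group $\mathrm{Gal}(\overline\BQ/\BQ)$ permutes $S(X)$ through its action on them \cite[Th\'eor\`eme VII.6]{LL}.
\item The slopes at every closed point lie in $[\frac{1-n}2,\frac{n-1}2]$. They equal $\nu(\CL)$ at almost every point, and $\nu_a-\nu_{a+1}\le1$ \cite[\S1.3]{DK}.
\item There is an $F$-isocrystal $\CE$ on $X$, with coefficients in $\overline\BQ_p$, that has the same Frobenius eigenvalues as $\CL$ \cite{Abe}. It stays irreducible over all finite extensions of $\BF_q$, so its underlying isocrystal is irreducible.
\end{enumerate}

Fix a multiple $k\ge2r$ of $n$. Let $c(\CL',\CL)$ be the coefficient of $T^k$ in the $L$-function of $\CL'\otimes\CL^\vee$.

\begin{lem}\label{RS}
We have $c(\CL',\CL)\ne0$ if and only if $\CL'=\CL$. For $b\ge1$, the proportion of $\CL\in S(X)$ with $v(c(\CL,\CL))>b$ is $O(1/b)$, with a constant that depends only on $n,g,m$.
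\end{lem}
\begin{proof}
If $\CL'\ne\CL$, the $L$-function is a polynomial of degree $2r-2$. If $\CL'=\CL$, it is $Q(T)/(1-T)(1-qT)$, where $Q$ has degree $2r$ and $Q(1)=q^rQ(1/q)$. Therefore
\[
c(\CL,\CL)=Q(1)\,\frac{q^{k+1-r}-1}{q-1},
\]
and this is nonzero because $H^1$ is pure of weight one. By (2), (3) and the Euler product, there is a constant $a$ such that $q^ac(\CL,\CL)$ is an algebraic integer whose conjugates have absolute value at most $q^{2a}$. The product of these numbers over $S(X)$ is a nonzero rational integer, by (2). So their valuations are nonnegative, with mean at most $2am$.
\end{proof}

\subsection{Passing to the limit}\label{seclim}\;

From now on we fix $m\ge1$, an infinite set of primes with a nonprincipal ultrafilter, and a curve $X_p/\BF_{p^m}$ for each $p$ in the set. Limits, and the words ``almost all $p$'', refer to the ultrafilter. This is a device for obtaining estimates that are uniform in the curve.

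Let $W=W(\overline\BF_p)$, and let $\Fo_p$ be the ring of integers of an algebraic closure of $W[1/p]$. Over $\overline\BF_p$, the $q$-Frobenius of $X_p$ is a composition of relative Frobenius morphisms $F:X_{p,i}\to X_{p,i+1}$, indexed by $i\in\BZ/m$. Each $X_{p,i}$ is pointed by the image $o_i$ of $o$. The ultraproduct $\bk$ of the fields $\overline\BF_p$ is algebraically closed of characteristic zero, and the $X_{p,i}$ define pointed curves $C_i$ over $\bk$. We have $\lambda_{C_i}=\lambda_{X_p}$ for almost all $p$.

The inverse limit over $j$ of the ultraproducts of the rings $W/p^j$ is a complete discrete valuation ring with residue field $\bk$ and uniformizer $t=(p)_p$. We identify it with $\bk[[t]]$. A finitely presented object over $\bk[t]/t^j$ is defined over $R[t]/t^j$ for some finitely generated ring $R\subset\bk$. So it has a \emph{reduction} over $W/p^j$ for almost all $p$, which we denote by the same symbol. Constants in our estimates may depend on objects over $\bk[t]/t^j$, but not on $p$.

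By generic flatness, reduction preserves any given exact sequence, and commutes with any given proper direct image, for almost all $p$. It also commutes with the direct image from a moduli stack to its moduli space. Indeed, an equivariant module over a polynomial ring has a finite equivariant free resolution in characteristic zero, and for $p$ large the terms of the resolution have good filtrations \cite{AJ}, hence no higher group cohomology.

We fix one ring $R$, smooth over $\BZ$, over which the pointed curves $C_i$, the objects of \S\ref{secmu}, and the sections $s$ and $\tilde\kappa$ in the proof of Lemma \ref{interp} are defined. By smoothness and a diagonal argument, there are homomorphisms $R\to W$ that induce the inclusion $R\subset\bk[[t]]$ in the limit. We extend them by $t\mapsto p$. This gives liftings $\FX_i$ of the $X_{p,i}$ to $W$, and $M_{Hod}(C_i)$ specializes to the moduli space of $p$-connections on $\FX_i$.

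\subsection{The Cartier transform and very good splittings}\;

We recall the Cartier transform of nilpotent $p$-connections \cite{OV}, \cite{Sh}, \cite{LSZ15}. Let $(E,\nabla')$ be a family of $p$-connections on $\FX_{i+1}$ over a $W/p^j$-algebra. Assume that $(\nabla'_\partial)^e=0$ for $\partial=d/du$, with $u$ a local coordinate and $4e<p$. For a local lifting $\tilde F$ of $F$, the bundle $\tilde F^*E$ has the connection induced by $\nabla'$ and $d\tilde F/p$. Two liftings are compared by the finite Taylor series
\begin{equation}\label{taylor}
\sum_a\Big(\frac{\tilde F_1^*u-\tilde F_2^*u}p\Big)^a\,\frac{(\nabla'_\partial)^a}{a!}.
\end{equation}
Gluing gives a connection $\Fc(E)$ on $\FX_i$. We choose a lifting to $W$ of each closed point $z$ of each $X_{p,i}$, using the given one for $o_i$. The series (\ref{taylor}) also gives functorial isomorphisms of fibers
\[
\tau_z:E|_{F(z)}\xrightarrow{\sim}\Fc(E)|_z.
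\]

Let $I$ be the ideal of $\Lambda$ in $M_{Hod}$, which contains $t$, and let $\Lambda_J$ be defined by $I^J$. By Cayley--Hamilton, we can take $e=nJ$ for all the families over $\Lambda_J$. We write $h_{dR}$ for the de Rham--Hitchin morphism in characteristic $p$.

\begin{prop}\label{cartier}
For each $J$ and almost all $p$, the Cartier transform defines a morphism $\Fc:\Lambda_J(C_{i+1})\to M_{dR}(C_i)$ between the reductions. These morphisms are compatible as $J$ varies, and:
\begin{enumerate}
\item $\Fc$ maps $\Lambda$ isomorphically onto the fiber at $0$ of the flat morphism $h_{dR}$, and the ideals of $M_{dR}^{sss}$ and $M_{Dol}^{sss}$ induce the same ideal on $\Lambda$;
\item $\Fc$ lifts to a morphism $\pr^{-1}(\Lambda_J)\to P_{dR}$, which preserves the pair $(\CU|_o,l)$, and pulls the Chern classes of $\CU$ back to those of $F^*\CU$;
\item $\Fc^*\Theta$ is numerically equivalent to $\Theta^p$.
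\end{enumerate}
\end{prop}
\begin{proof}
Modulo $I$, we are dealing with modules on the nilpotent spectral curve $nX_{p,i+1}$. The transform of its structure sheaf is a splitting of the Azumaya algebra of differential operators. The local description above shows that, up to the sign of the Higgs field, $\Fc$ is the tensor product with this splitting. The line bundle attached to the splitting in \cite[Definition 3.6]{dCGZ} restricts to $\Fc(\CO,0)=\CO$ on the reduced curve. So the splitting is very good \cite[Lemma 3.7]{dCGZ}.

The stack of very good splittings is smooth over the Hitchin base. By \cite[Theorem 4.7]{dCGZ} and its proof, $\Fc|_\Lambda$ therefore extends to an isomorphism between $M_{Dol}$ and $M_{dR}$ over an \'etale neighborhood of $0$, which matches subobjects and multiplies their degrees by $p$. This shows that $\Fc$ preserves semistability, and it proves (1). Together with $\tau_o$, it gives the lifting in (2). The bundles $\Fc(E,a\theta)$, for $a\in\BA^1$, connect $\Fc(E,\theta)$ to $F^*E$, whence the statement on Chern classes. Finally, (3) follows because $F$ has degree $p$, so that $F^*$ multiplies $\int\mathrm{ch}_2$ by $p$.
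\end{proof}

We use boldface for products over $i\in\BZ/m$:
\[
\bD=\prod M_{dR}(C_i),\quad\bH=\prod\nolimits_{\BA^1}M_{Hod}(C_i),\quad\bL=\prod\Lambda(C_i),\quad\bG=\prod\nolimits_{\BA^1}\Gamma(C_i).
\]
Put $d=mr=\dim\bL$, so that $|S(X_p)|\sim p^d$. The letter $\Theta$ also denotes the product polarizations, the letter $I$ the ideal of $\bL$ in $\bH$, and $sss$ the locus where some factor is strictly semistable. The Cartier transforms, which shift the index by one, give a morphism $\Fc:\bL_J\to\bD$ for almost all $p$. Its degree grows with $p$, so it is not the reduction of a morphism over $\bk$.

\subsection{The points attached to a local system}\label{secpts}\;

Let $\CL\in S(X_p)$, with companion $\CE$. The successive Frobenius pullbacks of $\CE$ are realized by irreducible connections $\CE_i$ on the geometric generic fibers of the $\FX_i$. The Frobenius structure closes up the cycle, so that $\CE_i\cong F^*\CE_{i+1}$ for all $i\in\BZ/m$.

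An $F$-isocrystal comes from a crystal, so $\CE_i$ has a lattice preserved by $\nabla$. By Langton's theorem in the form \cite[Theorem 5.1]{Lan}, both $\nabla$ and $p\nabla$ have lattices with semistable reduction. We obtain a point
\[
\gamma(\CL)\in\bG(\Fo_p),\qquad\text{with image }(x,y)\in(\bD\times\bH)(\Fo_p).
\]
Choose an eigenline of the Frobenius of $\CE$ at $o$, and transport it to the fibers $\CE_i|_{o_i}$. Since $\pr$ is proper, this lifts $y_i$ to an $\Fo_p$-point of $P_{Hod}$. Let $E_i\subset\CE_i$ be the corresponding lattice.

On $\bG$ we have $I^a\subset(t)$ for some $a$. Hence $y$ is a point of $\bL_J$ modulo $p^j$ as soon as $J\ge aj$. It follows that, for almost all $p$, the full series (\ref{taylor}) converges on $E_{i+1}$ and agrees with its truncation modulo $p^j$. This series is the one that defines $F^*\CE_{i+1}$. So $V_i=\Fc(E_{i+1})$ is a lattice of $F^*\CE_{i+1}$ with semistable reduction, and we have the fixed point equation
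\begin{equation}\label{fix}
x\equiv\Fc(y)\pmod{p^j}.
\end{equation}
The same equation holds for the liftings to $P_{dR}$ and $P_{Hod}$, by our choice of the line. Write $\iota_i:V_i[1/p]\to E_i[1/p]$ for the identifications. The Frobenius of $\CE$ at a closed point is the alternating composition of the maps $\iota_i$ and $\tau_z$ along the orbit $z,F(z),\dots$ of a geometric point over it.

The normalized counting measures on the sets $S(X_p)$ induce a countably additive probability measure $\Prob$ on their ultraproduct, the Loeb measure \cite{Lo}. For $\CL$ in the ultraproduct, $\gamma(\CL)$ is a point with values in the ultraproduct of the rings $\Fo_p$. We replace the valuation by its limit, divide by the elements of infinite valuation, and invert those of valuation zero. This gives points $\gamma_i(\CL)\in\Gamma(C_i)(\Fo)$ as in \S\ref{secmu}, with reductions
\[
\red_i(\CL)\in\Gamma_0(C_i).
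\]
Concretely, let $Z\subset\bG_0$ be closed, with ideal $I_Z$. Then $\Prob(\red\in Z)$ is obtained by taking the proportion of $\CL\in S(X_p)$ at which $v(I_Z)\ge\epsilon$, passing to the limit in $p$, and then letting $\epsilon\to0$.

\section{Asymptotic cohomology}\label{secasy}

\subsection{Negligible sheaves}\;

The equation (\ref{fix}) leads us to intersect $\bG$ with the graph of $\Fc$. Let $\CG$ be a bounded complex of coherent sheaves on $\bD\times\bH$, with cohomology supported on $\bD\times\bL$. It comes from $\bD\times\bL_J$ for some $J$. For almost all $p$, put
\[
\Phi(\CG)=R\Gamma\big(\bL_J,L(\Fc,\mathrm{id})^*\CG\big),\qquad h^i(\CG)=\lim_p\,p^{-d}\,\mathrm{length}\,H^i\Phi(\CG).
\]
This does not depend on $J$, because $(\Fc,\mathrm{id})$ is a section of a flat projection. We say that $\CG$ is \emph{negligible} if $h^i(\CG)=0$ for all $i$. We write $\CG(K)$ for the twist by $\Theta^K$ from the factor $\bD$.

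Consider the sequences of $W$-modules of length $O(p^d)$, modulo the Serre subcategory of those of length $o(p^d)$. The $H^i\Phi$ form a cohomological functor $\BH^i$ with values in this abelian category, and $t$ acts on it as $p$.

\begin{lem}\label{est}
Let $\CN$ be a coherent sheaf on $\bL_J$ with support of dimension $e$, and let $a\in\BZ$. The length of $H^i(\CN\otimes\Fc^*\Theta^a)$ is $O(p^e)$. It is zero if $a>0$ and $i>0$, and it is $O(p^i)$ if $a<0$.
\end{lem}
\begin{proof}
By d\'evissage, we may assume that $\CN$ lives on an integral subvariety. By Proposition \ref{cartier}(3), the bundle $\Fc^*\Theta^a$ differs from $\Theta^{ap}$ by a numerically trivial line bundle. Such line bundles form a bounded family over $R$ \cite[XIII]{SGA6}. The estimates thus follow from Serre vanishing and Serre duality in bounded families. For the last one, we use that the $(-i)$-th cohomology sheaf of the dual of $\CN$ has support of dimension at most $i$.
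\end{proof}

\begin{lem}\label{negl}
The numbers $h^i(\CG)$ are finite, and:
\begin{enumerate}
\item if $\CG$ is supported on $\bD\times Z$ with $\dim Z<d$, then it is negligible;
\item if $\CG$ is supported on $\bD^{sss}\times\bL$, then it is negligible;
\item if $\CG$ is a sheaf, then $h^i(\CG)=0$ for $i\notin[-2d,d]$, and $h^i(\CG(K))=0$ for $i>0$ and $K\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
By d\'evissage, let $\CG$ be a sheaf on $\bD\times Z$ with $Z$ integral. It has a left resolution by sums of line bundles $\Theta^{-a}\boxtimes\Theta^{-b}|_Z$, and each $H^i\Phi(\CG)$ involves only finitely many terms. Lemma \ref{est} then gives the finiteness, (1), and the statements about positive degrees in (3).

Let $\sigma$ be a section of a power of $\Theta$ on $\bH$ that vanishes on $\bH^{sss}$ but on no component of $\bL$. By (1), multiplication by $\sigma$ is an isomorphism on $\BH^i$. Therefore $h^i(\CG)=0$ as soon as a power of $\sigma$, independent of $p$, kills the cohomology sheaves of $L(\Fc,\mathrm{id})^*\CG$ in degrees $i-d,\dots,i$. By Proposition \ref{cartier}(1), this is the case if those sheaves are killed by a fixed power of the ideal of $\bD^{sss}$. This proves (2).

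Finally, let $Z$ be a component of $\bL$. We can choose $\sigma$ so that $\CG$ is flat over $Z$ where $\sigma\ne0$. Since $\bD\setminus\bD^{sss}$ is smooth of dimension $2d$, the $2d$-th syzygy of $\CG$ is locally free away from $\bD^{sss}\times Z$ and $\{\sigma=0\}$. A fixed power of the ideal of this locus thus kills the cohomology sheaves in degrees $<-2d$, and we conclude in the same way.
\end{proof}

In particular, $\chi(\CG)=\sum(-1)^ih^i(\CG)$ is defined, and it is additive in triangles. By (1), the functor $\BH^i$ factors through the Verdier quotient by the complexes that dominate no component of $\bL$. So we can apply it to complexes, and to morphisms, that are only given on $\bD\times\Spec\CO_{\bH,\eta}$, with $\eta$ a generic point of $\bL$. Twisting by line bundles from $\bH$ has no effect on it.

\subsection{Vanishing up to bounded torsion}\;

We view $\CO_{\bG}$ as a coherent sheaf on $\bD\times\bH$. It has no $t$-torsion.

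\begin{prop}\label{acyc}
Fix $K\gg0$. For $i\ne0$, the numbers $h^i(\CO_{\bG}(K)/t^j)$ are bounded independently of $j$.
\end{prop}
\begin{proof}
Put $\CG=\CO_{\bG}(K)$. For $i>0$, apply Lemma \ref{negl}(3) to $\CG/t$ and use d\'evissage. For $i<0$, we work over $U=\Spec\CO_{\bH,\eta}$. By (\ref{dimsss}), this is a regular local scheme, with parameters $t,u_1,\dots,u_d$.

Choose a resolution of $\CG$ on $\bD\times U$ by sums of bundles $\Theta^{-a}$ with $a>0$. Let $Q$ be its part in degrees $[-2d,0]$. There is a triangle $Q\to\CG\to\CN[2d+1]$, with $\CN$ a sheaf. After inverting $t$, the sheaf $\CG$ is a line bundle on the graph of a morphism from $U[1/t]$ to the smooth locus of $\bD$. This graph is affine and is regularly embedded in codimension $2d$. Hence $\mathrm{Ext}^{2d+1}(\CG,\CN)[1/t]=0$. It follows that, for some $c$, multiplication by $t^c$ on $\CG$ factors through $Q$.

Given $j$, choose $J$ so that the $u_a^J$ kill $\CG/t^j$, and put $B=\CO_U/(t^j,u_1^J,\dots,u_d^J)$. The Koszul complex shows that $(\CG/t^j)[d]$ is a direct summand of $\CG\otimes^LB$. By Lemma \ref{est}, we have $\BH^i(\Theta^{-a}\boxtimes B)=0$ for $i<d$. Therefore $\BH^i(Q\otimes B)=0$ for $i<-d$. We conclude that $t^c$ kills $\BH^i(\CG/t^j)$ for $i<0$.

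This object then injects into $\BH^i$ of the cone of $t^c$ on $\CG/t^j$. For $j\ge c$ the cone is $\CG/t^c\oplus(\CG/t^c)[1]$, which does not depend on $j$.
\end{proof}

\section{Euler characteristics}\label{secchi}

In \S\ref{sechh} and \S\ref{sectaut} we consider a single transform $\Fc:\Lambda(C_{i+1})\to M_{dR}(C_i)$. The definitions of $\Phi$, $h^i$ and $\chi$, as well as Lemmas \ref{est} and \ref{negl}, apply to it with $r$ in place of $d$.

\subsection{The Hodge--Hitchin morphism}\label{sechh}\;

In characteristic $p$ there is a projective $\BG_m$-equivariant morphism $h_{Hod}:M_{Hod}\to A^{(1)}\times\BA^1$. It is $h_{dR}$ at $t=1$, and it is $h$ followed by the Frobenius of $A$ at $t=0$; see \cite{LP01}, \cite{dCZ}.

\begin{lem}\label{whole}
Let $\CN$ be a coherent sheaf on $M_{dR}$ with support of dimension $e\le r$. Then $\chi(\CN\boxtimes\CO_\Lambda)=\deg\CN$, and the cohomology of $\Phi(\CN\boxtimes\CO_\Lambda)$ has dimension $O(p^e)$.
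\end{lem}
\begin{proof}
Extend $\CN$ to a $\BG_m$-equivariant coherent sheaf on $M_{Hod}$, flat over $\BA^1$, with fiber $\CN_0$ at $t=0$. The derived direct image of its reduction under $h_{Hod}$ is an equivariant perfect complex on $A^{(1)}\times\BA^1$. By Proposition \ref{cartier}(1), its fiber at $(0,1)$ is $\Phi(\CN\boxtimes\CO_\Lambda)$. Its restriction to $t=0$ is the Frobenius direct image of $Rh_*\CN_0$, which has rank $p^r\deg\CN$. This gives the first statement.

By equivariance and semicontinuity, it remains to bound the fiber at $(0,0)$. This is the Koszul complex of $Rh_*\CN_0$ for $a_1^p,\dots,a_r^p$, where the $a_s$ are any linear coordinates on $A$. We choose them so that $a_1,\dots,a_e$ have finitely many common zeros on the support. The Koszul homology for $a_1^p,\dots,a_e^p$ then has dimension at most $p^e$ times the one for $a_1,\dots,a_e$. Each further element at most doubles this dimension.
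\end{proof}

The following lemma was used in Proposition \ref{lambda}. Its proof applies to any curve in characteristic zero, after spreading out.

\begin{lem}\label{mass}
The sum of $e_Y\deg(Y_y)$ over the components $Y$ of $\Gamma_0$ that dominate $\Lambda_\alpha$ is $m_\alpha$.
\end{lem}
\begin{proof}
Let $y\in\Lambda_\alpha$ be general. Choose $r$ functions on $M_{Hod}$ near $y$ that restrict to local coordinates on $\Lambda_\alpha$. Let $T$ be the spectrum of the completed local ring at $y$ of their zero locus. It is regular of dimension $r+1$. The base change $\Gamma_T$ has no $t$-torsion, and its special fiber has cycle $\sum e_Y[Y_y]$.

In characteristic $p$, take the Koszul complex on $\Gamma_T$ of the coordinates of $h_{dR}$, and push it forward to $T$. We get a coherent complex $\CK$, and $\CK/t$ is supported at $y$. By the proof of Lemma \ref{whole}, the Euler characteristic of $\CK/t$ is $p^r\sum e_Y\deg(Y_y)$. Where $t\ne0$, the complex $\CK$ is the Koszul complex on $T$ of the coordinates of $h_{Hod}$. These cut out a scheme that is finite and flat over $\overline\BF_p[[t]]$, and its special fiber has length $p^rm_\alpha$. The lemma follows by comparing the two computations of the rank of $\CK$.
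\end{proof}

\subsection{The contribution of one component}\label{sectaut}\;

The next result is the source of the independence in (\ref{law}).

\begin{prop}\label{one}
Let $\CN$ be a coherent sheaf on $M_{dR}$ with support of dimension at most $r$. Then
\[
\chi(\CN\boxtimes\CO_{\Lambda_\alpha})=\deg(\CN)\vol(\Lambda_\alpha).
\]
\end{prop}
\begin{proof}
By Lemma \ref{whole}, it suffices to show that $\chi(\CN\boxtimes\CO_{\Lambda_\alpha})/\vol(\Lambda_\alpha)$ does not depend on $\alpha$. By d\'evissage and Lemma \ref{negl}(2), we may assume that $\CN=\CO_Z$, with $Z$ integral and not contained in $M_{dR}^{sss}$.

Put $f=n-1$. We embed $P_{Hod}$ in a smooth space. Let $\CP$ be the moduli space of triples $(E,\nabla,l)$, stable for a small parabolic weight on $l\subset E|_o$, where the $t$-connection $\nabla$ may have a logarithmic pole at $o$ with residue in $\mathrm{Hom}(E|_o/l,l)$; see \cite{Al}. It carries a universal bundle $\CU$, and it is smooth over $\BA^1$ of relative dimension $2(r+f)$. Its $\BG_m$-action has limits at zero, by Langton's argument \cite{Si10}, and has a proper fixed locus. So the restrictions from $H^*(\CP)$ to the cohomology of the fibers $\CP_0$ and $\CP_1$ are isomorphisms \cite[\S1.3]{HR}. The subspace $P_{Hod}$ is the zero locus of the residue, which is a section of $N=\mathcal Hom(\CU|_o/l,l)$. Over the stable locus, $N$ is the relative cotangent bundle of $\pr$.

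Let $\mathbb T$ be the free graded-commutative $\BQ$-algebra on the K\"unneth components of the Chern classes of $\CU$. The symplectic group of $H^1$ of the curve acts on it.

\textbf{Claim 1:} over $\mathbb C$, the map $\mathbb T\to H^*(\CP_0)$ is surjective in degree $2(r+f)$, and in this degree it is invariant under the symplectic group.

The space $\CP_0$ retracts onto its nilpotent cone, which has pure dimension $r+f$. So the components of this cone form a basis of $H_{2(r+f)}(\CP_0)$. The bundle of full flags of $\CU|_o/l$ is a closed subvariety of a moduli space of strongly parabolic Higgs bundles with full flags and generic weights. The preimages of our components are distinct components of the nilpotent cone of that space. Its cohomology is generated by the K\"unneth components of the Chern classes of $\CU$ and by the Chern classes of the flag. This is the parabolic form \cite[\S1.1]{LeeLee} of Markman's theorem \cite{Ma}; a Hecke modification along the flag makes the degree prime to $n$. By the projection formula, no nonzero combination of our components pairs to zero with $\mathbb T$. This gives the surjectivity.

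The groups $H_{2(r+f)}(\CP_0)$ form a local system on the moduli stack of pointed curves. Its monodromy is finite, since it permutes the components for a general curve. A subgroup of finite index of $Sp_{2g}(\BZ)$ is Zariski dense, so the invariance follows, and Claim 1 is proved.

Let $\tilde Z\subset P_{dR}$ and $\tilde\Lambda_\alpha\subset P_{Dol}$ be the closures of the preimages of the stable parts of $Z$ and $\Lambda_\alpha$. Let $[\tilde Z]\in H^{2(r+f)}(\CP_1)$ be the cycle class, which we take to be zero if $\dim Z<r$.

\textbf{Claim 2:} $\displaystyle(-1)^fn\,\chi(\CO_Z\boxtimes\CO_{\Lambda_\alpha})=\lim_p\,p^{-r}\int_{\tilde\Lambda_\alpha}\Fc^*[\tilde Z]$.

For a coherent sheaf $\CG$ on $P_{dR}$, consider $R\Gamma(\tilde\Lambda_\alpha,L\Fc^*\CG)$. By Proposition \ref{cartier}(2), the pullback of $\Theta^a\otimes(\det\CU|_o)^b$ is the product of $\pr^*\Fc^*\Theta^a$ with a fixed line bundle. So Lemma \ref{est} applies after pushing forward by $\pr$. The proof of Lemma \ref{negl} then gives an additive Euler characteristic $\tilde\chi(\CG)$, normalized by $p^r$, that depends only on the restriction of $\CG$ to the stable locus. By the projection formula,
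\[
\tilde\chi(\CO_{\tilde Z}\otimes\wedge^aN^\vee)=\chi(\BP^f,\wedge^aT_{\BP^f})\cdot\chi(\CO_Z\boxtimes\CO_{\Lambda_\alpha}).
\]
Now regard $\CO_{\tilde Z}$ as a perfect complex on $\CP_1$, and take its derived restriction to $P_{dR}$. Over the stable locus, the cohomology sheaves of the restriction are the $\CO_{\tilde Z}\otimes\wedge^aN^\vee$. Since $\sum(-1)^a\chi(\BP^f,\wedge^aT_{\BP^f})=(-1)^fn$, its $\tilde\chi$ is the left-hand side of Claim 2. By Riemann--Roch on $\tilde\Lambda_\alpha$, it is also the right-hand side, because $\mathrm{ch}(\CO_{\tilde Z})$ vanishes below the codimension of $\tilde Z$. This proves Claim 2.

We choose generators of $\mathbb T$ as follows. Let $\xi=c_1(\CU|_o)/n$. Let $a_s$, $b_s$ and $e_s$ be the K\"unneth components, along $H^0$, $H^1$ and $H^2$ of the curve, of the $s$-th Chern class of the formal twist $\CU(-\xi)$. They have degrees $2s$, $2s-1$ and $2s-2$, and $a_1=e_1=0$. Over the stable locus they are pulled back by $\pr$. The classes $b_1$ and $e_2$ are pulled back by $\pr$ everywhere: $b_1$ comes from $\Pic^0$, and $e_2$ is a combination of $\Theta$ and a quadratic expression in $b_1$.

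By Claim 1, we can represent $[\tilde Z]$ by an element $u\in\mathbb T$. This identity, and the values of the functionals $\int_{\tilde\Lambda_\alpha}$ on $\mathbb T$, specialize to $\ell$-adic cohomology for almost all $p$. On the cohomology of the curves, $F^*$ is the identity on $H^0$, a similitude with multiplier $p$ on $H^1$, and multiplication by $p$ on $H^2$. By Proposition \ref{cartier}(2) and the invariance in Claim 1, we can therefore compute the integral in Claim 2 by substituting
\[
\xi\mapsto\xi,\qquad a_s\mapsto a_s,\qquad b_s\mapsto p^{1/2}b_s,\qquad e_s\mapsto p\,e_s.
\]

Write a monomial of $u$ as $u'u''$, where $u'$ collects the factors $b_1$ and $e_2$. The monomial gets multiplied by $p^{r+f-\Delta}$, where $\Delta$ is the sum over the factors of $u''$ of the numbers $1$, $s$, $s-1$, $s-2$ for $\xi$, $a_s$, $b_s$, $e_s$ respectively. Only the monomials with $\Delta\le f$ can contribute to the limit. By inspection, $\deg u''\le4\Delta$, and $\deg u''\le3\Delta$ if $n=2$. So for these monomials we have $\deg u'\ge2r-2f$, and $\deg u'\ge2r-1$ if $n=2$. In both cases, (\ref{dimsss}) gives $\deg u'>2\dim\Lambda^{sss}$.

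It follows that $u'$ lifts to the compactly supported cohomology of the stable part of $\Lambda_\alpha$. We may then integrate along the fibers $\BP^f$ first. The result is zero unless $\xi^f$ divides $u''$, that is, unless $u''=\xi^f$. Therefore the limit in Claim 2 has the form $\int_{\Lambda_\alpha}u_0$, where $u_0$ is a polynomial in $\Theta$ and $H^1(\Pic^0)$ that does not depend on $\alpha$.

Finally, let $\Lambda^0_\alpha\subset\Lambda_\alpha$ be the locus of trivial determinant. Under the finite cover $\Pic^0\times\Lambda_\alpha^0\to\Lambda_\alpha$, the class $\Theta$ pulls back to the sum of $\Theta|_{\Lambda_\alpha^0}$ and a fixed class on $\Pic^0$. So both $\int_{\Lambda_\alpha}u_0$ and $\vol(\Lambda_\alpha)$ are multiples of $\Theta^{r-g}\cdot[\Lambda_\alpha^0]$ by constants independent of $\alpha$.
\end{proof}

\subsection{Sheaves that vary along the nilpotent cone}\;

We return to the product $\bD\times\bH$.

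\begin{lem}\label{freeze}
Let $\CG$ be a coherent sheaf on $\bD\times Z$, where $Z$ is a component of $\bL$. For a general point $y\in Z$ we have $\chi(\CG)=\chi(\CG_y\boxtimes\CO_Z)$.
\end{lem}
\begin{proof}
Let $\Omega$ be an algebraic closure of $\bk(Z)$. A coherent sheaf on $\bD_\Omega$ is defined over a finite extension of $\bk(Z)$. We define its $h^i$ by pushing it forward to $\bD_{\bk(Z)}$ and dividing by the degree of the extension. This extends $\chi$ to an additive function of coherent sheaves on $\bD_\Omega$.

The generic point and $y$ are two $\Omega$-points of the locus over which $\CG$ is flat. Join them by a curve. We obtain a smooth projective connected curve $T$ over $\Omega$ and a $T$-flat sheaf $\CG'$ on $\bD\times T$, two fibers of which are the sheaves to be compared. The function $z\mapsto\chi(\CG'_z)$ respects linear equivalence, so it defines a homomorphism $\Pic(T)\to\BR$.

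This function is bounded. Indeed, a resolution of $\CG'$ restricts to resolutions of all the $\CG'_z$ by the same sums of powers of $\Theta$, and only the degrees in $[-2d,d]$ matter. Every class in $\Pic^0(T)$ is a difference of two effective divisors of degree equal to the genus of $T$. So the homomorphism is bounded on $\Pic^0(T)$, and hence it vanishes there.
\end{proof}

\begin{cor}\label{chi}
Let $\CG_i$ be a coherent sheaf on $\Gamma_0(C_i)$ whose $2r$-cycle is the part of $[\Gamma_0]$ that lies in a closed subset $Z_i$. Then $\chi(\boxtimes_i\,\CG_i)=\prod_i\mu(Z_i)$.
\end{cor}
\begin{proof}
Filter the direct image of each $\CG_i$ by sheaves $\CN_i$ on products $M_{dR}(C_i)\times\Lambda_{\alpha_i}$, where $\Lambda_{\alpha_i}$ is a component of $\Lambda(C_i)$. By Lemma \ref{freeze}, the K\"unneth formula and Proposition \ref{one},
\[
\chi(\boxtimes_i\,\CN_i)=\prod_i\chi(\CN_{i,y_i}\boxtimes\CO_{\Lambda_{\alpha_{i+1}}})=\prod_i\deg(\CN_{i,y_i})\vol(\Lambda_{\alpha_{i+1}}).
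\]
Since the product is cyclic, we can replace $\alpha_{i+1}$ by $\alpha_i$. We then sum over the graded pieces.
\end{proof}

The following lemma is the only place where the assumption $m\ge2$ is needed.

\begin{lem}\label{two}
Let $m\ge2$, fix $i$, and let $Z\subset M_{dR}(C_i)\times\Lambda(C_i)$ be closed of dimension less than $2r$. Every coherent sheaf supported on the preimage of $Z$ in $\bD\times\bL$ is negligible.
\end{lem}
\begin{proof}
We may assume that $Z$ is integral and, by Lemma \ref{negl}(1), that it dominates a component $\Lambda_\alpha$. Its general fiber $Z_y$ has dimension less than $r$. Let $\CG$ be the structure sheaf of the preimage of $Z$. It suffices to show that $\CG(K)$ is negligible for $K\gg0$. Indeed, the Koszul complex of a generating set of sections of a power of $\Theta$ then gives the same for all $K$. The general case follows by d\'evissage and by taking left resolutions by twists of $\CG$.

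Resolve $\CO_Z$ on $M_{dR}(C_i)\times\Lambda_\alpha$ by sums of bundles $\Theta^{-a}\boxtimes\Theta^{-b}$. Take $K$ larger than all the $a$ that occur in degrees $\ge-3d-2$. Let $\CK$ be the resulting complex on $\Lambda_\alpha$, whose terms are sums of the bundles
\[
H^0\big(\Lambda(C_{i+1}),\Fc^*\Theta^{K-a}\big)\otimes\Theta^{-b}.
\]
Each term is a sum of $O(p^r)$ fixed line bundles. In degrees $\ge-2d$, the fiber of $\CK$ at a general point $y$ computes $\Phi(\CO_{Z_y}(K)\boxtimes\CO_{\Lambda(C_{i+1})})$. By Lemma \ref{whole} and semicontinuity, the cohomology sheaves of $\CK$ in these degrees have rank $O(p^{r-1})$.

Since $i+1\ne i$ in $\BZ/m$, the complex $\Phi(\CG(K))$ is computed in degrees $\ge-2d$ by the tensor product of $H^0(\Lambda_\alpha,\CK\otimes\Fc^*\Theta^K)$ with a vector space of dimension $O(p^{d-2r})$. Each line bundle in $\CK$ contributes $cp^r+O(p^{r-1})$ sections, with the same constant $c$. A differential of generic rank $s$ is injective on the sum of $s$ of these line bundles. So its rank on sections is at least $s(cp^r-O(p^{r-1}))$. It follows that the cohomology of $H^0(\Lambda_\alpha,\CK\otimes\Fc^*\Theta^K)$ has dimension $O(p^{2r-1})$, which proves the lemma.
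\end{proof}

\section{Equidistribution}\label{secequi}

\subsection{Interpolation by Hecke eigenvalues}\;

Let $I_{sss}$ be the ideal of $\bH^{sss}$.

\begin{lem}\label{interp}
There are arbitrarily large powers $B$ of $\Theta\boxtimes\Theta$ on $\bD\times\bH$, and for each of them a constant $b$, with the following property. Fix $j$, and then $J\gg0$. For almost all $p$, and for each $\CL\in S(X_p)$ at which $v(I_{sss})\le1$, there is a section
\[
f_\CL\in H^0\big(\bL_J,(\Fc,\mathrm{id})^*B\big)\otimes_W\Fo_p
\]
whose value at $y(\CL')$ is zero modulo $p^j$ for all $\CL'\ne\CL$, and whose value at $y(\CL)$ is the class of an element of valuation at most $b+v(c(\CL,\CL))$.

The same holds on $\pr^{-1}(\bL_J)$ without the condition on $I_{sss}$, with $B$ a product of powers of the bundles $\Theta$ and $\det\CU|_o$.
\end{lem}
\begin{proof}
We first work in characteristic zero, on the moduli stack over $\bD\times\bH$, with its universal bundles $V_i$ and $E_i$. Over the stable part of the graph of the scaling action, where $t\ne0$, the isomorphisms $\iota_i:V_i\to E_i$ are defined up to scalars. For points $z_{i1},\dots,z_{ik}$ of $C_i$, the tensor
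\[
\kappa=\bigotimes_i\Big(\iota_i(z_{i1})\otimes\dots\otimes\iota_i(z_{ik})\otimes\big(\det\iota_i(o_i)\big)^{-k/n}\Big)
\]
does not depend on these scalars. It is a section of a vector bundle that is defined on the product of $\prod C_i^k$ with the whole stack.

Cover $\prod C_i^k$ by finitely many affine open subsets. Choose finitely many sections $s$ of a power $B_0$ of $\Theta\boxtimes\Theta$, whose nonvanishing loci are affine and have union $\bD\times(\bH\setminus\bH^{sss})$. Taking invariants is exact, so on each chart $\kappa$ extends from the graph to the locus $st\ne0$. For $c$ large, $(st)^c\kappa$ therefore extends to a section $\tilde\kappa$ over the product of the chart with the whole stack. Put $B=B_0^c$.

We now specialize to $W$, and fix $\CL$. Expand the Euler product that defines $c(\CL',\CL)$, and use the description of Frobenius in \S\ref{secpts}. As a function of $\CL'$, this number is a linear combination of contractions of the tensors $\bigotimes_i\iota_i(z_{i1})\otimes\dots\otimes\iota_i(z_{ik})$ with maps $\tau_z$. The coefficients depend only on $\CL$. By \S\ref{secls}(3), their valuations are at least $-b_0$ for a constant $b_0$. Our normalization says that $\prod_i\det\iota_i(o_i)\det\tau_{o_i}=1$, so we can use $\kappa$ in place of these tensors.

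The maps $\tau_z$ are defined on the stack over $\bL_J$. Pull $\tilde\kappa$ back by $(\Fc,\mathrm{id})$, form the same combination of contractions, and multiply it by $p^{b_0}$. This gives a section $f_\CL$ of $(\Fc,\mathrm{id})^*B$ on the stack, hence on $\bL_J$. By (\ref{fix}), and since the $\CE_i$ are irreducible, its value at $y(\CL')$ is
\[
p^{b_0+c}\,s(\gamma(\CL'))^c\,c(\CL',\CL)\pmod{p^j}.
\]
The ideal generated by the sections $s$ contains a power of $I_{sss}$. So we can choose $s$ with bounded valuation at $\gamma(\CL)$, and the first statement follows.

On the fine moduli spaces, the $\iota_i$ are defined on the whole graph over $t\ne0$. We can then use sections $s$ of an ample line bundle with no common zero, and the same argument gives the second statement.
\end{proof}

\subsection{The equidistribution theorem}\;

\begin{thm}\label{equi}
If $m\ge2$, then for all closed subsets $Z_i\subset\Gamma_0(C_i)$ we have
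\[
\Prob\big(\red_i\in Z_i\text{ for all }i\big)=\prod_{i\in\BZ/m}\mu(Z_i).
\]
If $m=1$, the same holds when $Z_0$ is the preimage of a closed subset of $\Lambda$.
\end{thm}
\begin{proof}
By Lemma \ref{RS}, the limit of $v(c(\CL,\CL))$ is almost surely finite. So in each estimate below we may restrict to those $\CL$ for which $v(c(\CL,\CL))\le b'$, and let $b'\to\infty$ at the end.

We first show that the reduction of $y$ is almost surely stable. Let $\epsilon>0$, and let $S'$ be the set of such $\CL$ at which the ideal of $\bL^{sss}$ has valuation at least $\epsilon$. Fix $j>b+b'$. Evaluation modulo $p^j$ at the points of $S'$ factors through the sections on the preimage under $\pr$ of a fixed thickening of $\bL^{sss}$. By Proposition \ref{cartier}(2) and Lemma \ref{est}, this module of sections has length $O(p^{d-1})$. By the second part of Lemma \ref{interp}, it has length at least $(j-b-b')|S'|$. Therefore $|S'|=o(p^d)$. In particular, $v(I_{sss})\le1$ almost surely, and we can use the first part of Lemma \ref{interp} from now on. We take $B$ large enough for Proposition \ref{acyc}.

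For $Z\subset\bG_0$ closed, put $\CG_{Z,j}=B\otimes\CO_{\bG}/(t^j,I_Z^J)$, with $J\ge j/\epsilon$ large. If $v(I_Z)\ge\epsilon$ at $\gamma(\CL)$, then (\ref{fix}) shows that evaluation at $y(\CL)$ modulo $p^j$ factors through $H^0\Phi(\CG_{Z,j})$. So Lemma \ref{interp} gives
\begin{equation}\label{ub}
\Prob\big(v(I_Z)\ge\epsilon,\ v(c(\CL,\CL))\le b'\big)\le\frac{h^0(\CG_{Z,j})}{j-b-b'}.
\end{equation}

Let $m\ge2$. If $Z$ is the preimage of a nowhere dense closed subset of one $\Gamma_0(C_i)$, then $\CG_{Z,j}$ is negligible by Lemma \ref{two}. Hence $\Prob(\red\in Z)=0$.

Next, let $Z=\prod Y_i$ run through the components of $\bG_0$. For $J$ large, the morphism
\[
B\otimes\CO_{\bG}/t^j\longrightarrow\bigoplus_Z\CG_{Z,j}
\]
is an isomorphism away from the locus where some coordinate lies on two components. So its kernel and cokernel are negligible. By Proposition \ref{acyc}, the numbers $h^i(\CG_{Z,j})$ for $i\ne0$ are bounded independently of $j$. By Corollary \ref{chi}, applied to the graded pieces of the $t$-adic filtration, we have $\chi(\CG_{Z,j})=j\prod\mu(Y_i)$. Letting $j\to\infty$ in (\ref{ub}), and then $b'\to\infty$ and $\epsilon\to0$, we obtain
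\[
\Prob\big(\red\in\textstyle\prod Y_i\big)\le\prod\mu(Y_i).
\]
The events on the left cover the whole space, and the numbers on the right add up to $1$ by Lemma \ref{mass}. So all these inequalities are equalities, and the theorem follows for $m\ge2$.

For $m=1$ we argue in the same way with the preimages of the components $\Lambda_\alpha$, using Lemma \ref{negl}(1) in place of Lemma \ref{two}.
\end{proof}

\section{Newton polygons}

It remains to compare $\nu(\CL)$ with the polygons $\delta(\gamma_i(\CL))$. In general, a Newton polygon is only bounded in terms of the relative positions of lattices. Here there is equality, because a horizontal map cannot be small on a subconnection of a lattice with irreducible reduction.

\begin{lem}\label{add}
Let $\CL$ be in the ultraproduct of the $S(X_p)$. Assume that each $\red_i(\CL)$ is stable in both factors, and that the $s$-th exterior power of its connection is irreducible. Then the sums of the $s$ smallest entries of $m\lim_p\nu(\CL)$ and of $\sum_i\delta(\gamma_i(\CL))$ are equal.
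\end{lem}
\begin{proof}
We work over the completed function fields of the $\FX_i$, with their Gauss valuations, and we choose liftings $\tilde F$ of Frobenius. We scale the lattices so that $v(\det\iota_i)=0$, and we replace $V_i$, $E_i$ and $\iota_i$ by their $s$-th exterior powers, of rank $N$. The valuation of a map between lattices is the smallest valuation of its entries. So the limit of $v(\iota_i)$ is the sum of the $s$ smallest entries of $\delta(\gamma_i)$. Since $V_i=\tilde F^*E_{i+1}$, we can form
\[
\phi_e=\iota_0\circ\tilde F^*\iota_1\circ\dots\circ(\tilde F^*)^{e-1}\iota_{e-1}.
\]
For $e$ divisible by $m$, these are the iterates of the Frobenius structure. Hence the sum of the $s$ smallest entries of $\nu(\CL)$ is $\lim_e v(\phi_e)/e$; see \cite[\S1.4]{Ka}.

Let $\beta$ be a row of $\iota_i$ of smallest valuation, scaled to have valuation zero. Its limit reduces to a nonzero vector of the dual of an irreducible connection. So the reductions of $\beta,\nabla_\partial\beta,\dots,\nabla_\partial^{N-1}\beta$ form a basis. In other words, the valuation of their determinant tends to zero with $p$. By the Leibniz rule, there are numbers $\epsilon_p\to0$ such that, for every vector $u$ of $V_i[1/p]$,
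\[
\min_{a<N}v\big(\iota_i(\nabla_\partial^au)\big)\le v(\iota_i)+v(u)+\epsilon_p.
\]

Let $\psi:V'[1/p]\to V_i[1/p]$ be horizontal, where $V'$ is a lattice preserved by the connection. Apply the inequality to $u=\psi(u')$, with $u'\in V'$ and $v(u)=v(\psi)$. Since $\nabla_\partial^au\in\psi(V')$, we get
\[
v(\iota_i)+v(\psi)\le v(\iota_i\circ\psi)\le v(\iota_i)+v(\psi)+\epsilon_p.
\]
The pullback $\tilde F^*$ preserves valuations, horizontal maps, and lattices preserved by the connection. By induction, $v(\phi_e)$ differs from $\sum_{i<e}v(\iota_i)$ by at most $e\epsilon_p$. We divide by $e$, let $e\to\infty$, and then pass to the limit in $p$.
\end{proof}

\begin{thm}\label{main}
Fix $n,g,m\ge2$, and let $\varphi:\BR^n\to\BR$ be continuous. As $p\to\infty$, the difference
\[
\frac1{|S(X)|}\sum_{\CL\in S(X)}\varphi(\nu(\CL))-\int\varphi\Big(\frac{\delta^1+\dots+\delta^m}m\Big)\,d\lambda_X(\delta^1)\cdots d\lambda_X(\delta^m)
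\]
tends to zero, uniformly over all the smooth projective geometrically connected curves $X$ of genus $g$ over $\BF_{p^m}$.
\end{thm}
\begin{proof}
Otherwise, there are curves $X_p$, for infinitely many $p$, for which the difference stays away from zero. We apply \S\ref{seclim} to them. By Theorem \ref{equi}, almost surely each $\red_i(\CL)$ lies on a single component $Y_i$, with $\mu(Y_i)>0$, and in the open subsets of $Y_i$ given by Lemmas \ref{const} and \ref{wedge}. Moreover, the $Y_i$ are independent, with law $\mu$. Lemma \ref{add}, for all $s$, gives
\[
\lim_p\nu(\CL)=\frac1m\sum_i\delta_{Y_i}
\]
almost surely. The polygons stay in a compact set, and $\lambda_{C_i}=\lambda_{X_p}$ for almost all $p$. So the limit of the difference is zero, which is a contradiction.
\end{proof}

\begin{thm}\label{prime}
Let $X_p/\BF_p$ be curves of genus $g$ with $p\to\infty$ and with the same measure $\lambda=\lambda_{X_p}$. Every weak limit of the distributions of $\nu$ on $S(X_p)$ has the same masses at $0$ and at $\rho$ as $\lambda$, and gives no mass to the set $0<\nu_1-\nu_n<1$. In particular, Theorem \ref{main} also holds for $m=1$ when $n=2$.
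\end{thm}
\begin{proof}
By Theorem \ref{equi}, the reduction of $y$ lies in a given dense open subset of $\Lambda_\alpha$ with probability $m_\alpha\vol(\Lambda_\alpha)$. It is almost surely stable, and then so is the reduction of $x$, by (\ref{fix}) and Proposition \ref{cartier}(1). Lemma \ref{add} thus applies for $s=1$ and $s=n-1$. It shows that $\nu_1-\nu_n$ tends to $\delta_1-\delta_n$. We have $\nu=0$ if and only if $\nu_1-\nu_n=0$. By \S\ref{secls}(3), we have $\nu=\rho$ if and only if $\nu_1-\nu_n=n-1$. We conclude by Lemma \ref{delta} and Proposition \ref{lambda}.
\end{proof}

\begin{cor}\label{isoclinic}
Fix $n,g\ge2$, $m\ge1$ and $0<\epsilon<1/m$. As $p\to\infty$, and uniformly in $X/\BF_{p^m}$, the proportion of $\CL\in S(X)$ with $\nu_1-\nu_n<\epsilon$ tends to $w_{g,n}^{\,m}$. The proportion with $\nu(\CL)$ within $\epsilon$ of $\rho$ is at least $\lambda_X(\{\rho\})^m-o(1)$, and so it stays away from zero.
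\end{cor}
\begin{proof}
This follows from Theorems \ref{main} and \ref{prime} and from Proposition \ref{lambda}. Indeed, a mean of $m$ atoms of $\lambda_X$ is either zero or satisfies $\delta_1-\delta_n\ge1/m$.
\end{proof}

\begin{rmk}
In rank two, $\lambda_X=w[0]+(1-w)[\rho]$ for every curve, with $w=(2/\pi^2)^{g-1}\zeta(2g-2)$. So for every fixed $m\ge1$, the number $m(\nu_1-\nu_2)$ converges in law to a binomial variable with parameters $m$ and $1-w$. For $m=1$ and $n\ge3$, the only missing ingredient for the full law is Lemma \ref{two}. We do not know whether that lemma holds for $m=1$.
\end{rmk}

\begin{thebibliography}{dCMSZ}

\bibitem[Ab]{Abe} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).

\bibitem[AY]{AY} T.~Abe, H.~Yu, \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.

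\bibitem[Al]{Al} D.~Alfaya, \emph{Moduli space of parabolic $\Lambda$-modules over a curve}, arXiv:1710.02080.

\bibitem[AJ]{AJ} H.~H.~Andersen, J.~C.~Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. 269 (1984).

\bibitem[BNR]{BNR} A.~Beauville, M.~S.~Narasimhan, S.~Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[CZ]{CZ} T.-H.~Chen, X.~Zhu, \emph{Non-abelian Hodge theory for algebraic curves in characteristic $p$}, Geom. Funct. Anal. 25 (2015).

\bibitem[dCGZ]{dCGZ} M.~A.~de Cataldo, M.~Groechenig, S.~Zhang, \emph{The de Rham stack and the variety of very good splittings of a curve}, arXiv preprint, November 2022.

\bibitem[dCMSZ]{dCMSZ} M.~A.~de Cataldo, D.~Maulik, J.~Shen, S.~Zhang, \emph{Cohomology of the moduli of Higgs bundles on a curve via positive characteristic methods}, arXiv:2105.03043.

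\bibitem[dCZ]{dCZ} M.~A.~de Cataldo, S.~Zhang, \emph{A cohomological non abelian Hodge theorem in positive characteristic}, Algebr. Geom. 9 (2022).

\bibitem[De]{De} P.~Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque 369 (2015).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).

\bibitem[DK]{DK} V.~Drinfeld, K.~S.~Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. 13 (2017).

\bibitem[EG]{EG} H.~Esnault, M.~Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. 225 (2020).

\bibitem[Gr]{Gr} M.~Groechenig, \emph{Moduli of flat connections in positive characteristic}, Math. Res. Lett. 23 (2016).

\bibitem[HH]{HH} T.~Hausel, N.~Hitchin, \emph{Very stable Higgs bundles, equivariant multiplicity and mirror symmetry}, Invent. Math. 228 (2022).

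\bibitem[HR]{HR} T.~Hausel, F.~Rodriguez Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque 370 (2015).

\bibitem[Ka]{Ka} N.~M.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[KW]{KW} Y.~Kondo, Y.~Wakabayashi, \emph{Explicit computation of the generic degree of the generalized Verschiebung in rank two}, arXiv:2509.03993.

\bibitem[Laf02]{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Laf11]{VL} V.~Lafforgue, \emph{Estim\'ees pour les valuations $p$-adiques des valeurs propres des op\'erateurs de Hecke}, Bull. Soc. Math. France 139 (2011).

\bibitem[LSZ15]{LSZ15} G.~Lan, M.~Sheng, K.~Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. 22 (2015).

\bibitem[LSZ19]{LSZ19} G.~Lan, M.~Sheng, K.~Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. 21 (2019).

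\bibitem[LP08]{LP08} H.~Lange, C.~Pauly, \emph{On Frobenius-destabilized rank-2 vector bundles over curves}, Comment. Math. Helv. 83 (2008).

\bibitem[Lan]{Lan} A.~Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. 19 (2014).

\bibitem[LP01]{LP01} Y.~Laszlo, C.~Pauly, \emph{On the Hitchin morphism in positive characteristic}, Int. Math. Res. Not. (2001).

\bibitem[Lau]{Lau} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).

\bibitem[LL]{LeeLee} J.~C.~Lee, S.~Lee, \emph{Generators for the cohomology of the moduli space of irregular parabolic Higgs bundles}, arXiv:2402.05380.

\bibitem[Lo]{Lo} P.~A.~Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. 211 (1975).

\bibitem[Ma]{Ma} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).

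\bibitem[OV]{OV} A.~Ogus, V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

\bibitem[Os]{Os} B.~Osserman, \emph{The generalized Verschiebung map for curves of genus 2}, Math. Ann. 336 (2006).

\bibitem[PP]{PP} C.~Pauly, T.~T.~Pham, \emph{Nonabelian Hodge theory in positive characteristic for rank-2 vector bundles over curves}, arXiv:2611.15312.

\bibitem[SGA6]{SGA6} P.~Berthelot, A.~Grothendieck, L.~Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[Sh]{Sh} A.~Shiho, \emph{Notes on generalizations of local Ogus--Vologodsky correspondence}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[Si94]{Si94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 and 80 (1994).

\bibitem[Si10]{Si10} C.~Simpson, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. 522 (2010).

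\bibitem[Wi]{Wi} E.~Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).

\bibitem[Yu]{Yu} H.~Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).

\bibitem[Zh]{Zh} S.~Zhang, \emph{Polynomiality of the generalized Verschiebung degree}, arXiv:2606.26070.

\end{thebibliography}
\end{document}
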